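\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage,hyperref}
\usepackage[parfill]{parskip}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rk}[thm]{Remark}
\newcommand{\Ql}{\overline{\mathbb Q}_l}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\D}{\mathscr D}
\newcommand{\C}{\mathscr C}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\I}{\mathcal I}
\newcommand{\N}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\tG}{\widetilde G}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Irr}{Irrep}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\tr}{tr}
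\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\IC}{IC}

\title{Crossed $S$-matrices and Character Sheaves\\ on Affine Algebraic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Let $G$ be any affine algebraic group over $\overline{\mathbb F}_p$, possibly disconnected. We define character sheaves on $G$, divide them into finite $\mathbb L$-packets, and attach a modular category to each packet. For every Frobenius map $F$, we prove that the trace functions of the $F$-stable character sheaves form an orthonormal basis of the class functions on the pure inner forms of $G^F$. The matrix relating this basis to the irreducible characters is block diagonal, and each block is a crossed $S$-matrix times an explicit positive constant. The same trace functions are the almost characters given by Shintani descent. Deshpande proved these statements when $G^\circ$ is solvable and conjectured them in general.
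\end{abstract}

\tableofcontents

\section{Introduction}

Let $G$ be an affine algebraic group over $\mathtt k=\overline{\mathbb F}_p$, with a Frobenius map $F$. A theory of character sheaves on $G$ should provide conjugation equivariant complexes whose trace functions form a basis of the class functions on $G^F$. It should also express that basis in terms of the irreducible characters.

For reductive groups, character sheaves were constructed by Lusztig \cite{L1,L2}. Shoji \cite{Sh} identified their trace functions with almost characters for connected groups with connected center. Lusztig later described both character sheaves and irreducible representations of connected reductive groups by categorical centers \cite{L3,L4,L5}; see also \cite{BFO,LY} and the recent work of Reeves \cite{R}.

For groups with $G^\circ$ unipotent, the theory is due to Boyarchenko and Drinfeld \cite{Bo1,Bo2,BD}. In this case Deshpande \cite[Thm.~2.30]{De3} showed that the blocks of the transition matrix are crossed $S$-matrices, and he related them to Shintani descent in \cite{De4}. He extended these results to groups with $G^\circ$ solvable in \cite{De5}, and conjectured that they hold for all groups \cite[Conj.~1.5]{De5}.

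In this paper we remove every hypothesis on the affine group $G$, and we impose none on $p$ or $q$. This proves the assertions of that conjecture about characters, crossed $S$-matrices and Shintani descent. We work only over $\overline{\mathbb F}_p$. We show that character sheaves are permuted by automorphisms of $G$, but we do not treat abstract autoequivalences of $\D_G(G)$. For reductive $G$ we do not compare our parametrization with Lusztig's explicit one.

Several ingredients come from earlier work. The reduction to the Heisenberg case follows \cite{BD,De2}. We handle that case with a version of the geometric Weil representation \cite{GH}, which was constructed for solvable groups in \cite{De2}. Truncated convolution and the simultaneous use of all cosets $GF^n$ are due to Lusztig \cite{L3,L5}, and the use of the Springer sheaf goes back to \cite{MV}. The main new step is arithmetic. Character values are algebraic integers, so by the Hadamard quotient theorem the irreducible characters are combinations of character sheaves with coefficients polynomial in $q^{\pm1/2}$. Verdier duality then forces these coefficients to be constant. We use neither cleanness nor any classification of character sheaves.

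We state the results in \S\ref{s:main} and reduce them to the Heisenberg case in \S\ref{s:red}. Character sheaves are constructed in \S\ref{s:heis}, their orthogonality is proved in \S\ref{s:ring}, and the fusion categories are built in \S\ref{s:trunc}. The proofs are completed in \S\ref{s:proof}.

\section{Preliminaries and main results}\label{s:main}

\subsection{Notation and conventions}
Fix a prime $l\ne p$ and an isomorphism $\Ql\cong\mathbb C$. All groups are perfectizations of affine algebraic groups over $\mathtt k$. Let $F$ be the Frobenius of an $\mathbb F_q$-structure on $G$. Put $\tG=G\rtimes\la F\ra$, and write $G^x$ for the centralizer in $G$ of $x\in\tG$. The category
\[
\D=\bigoplus_{n\in\Z}\D_n,\qquad \D_n=\D_G(GF^n),
\]
is braided $\Z$-crossed under convolution $*$ with compact supports \cite[\S4.1]{De3}.

For $n\neq0$, the group $G$ has finitely many orbits on $GF^n$, with finite stabilizers. Let $\Irr(G,F^n)$ be the set of conjugacy classes of pairs $(x,W)$, where $x\in GF^n$ and $W$ is an irreducible representation of $G^x$. The corresponding local systems $W_{loc}$ and their shifts are the simple objects of the semisimple category $\D_n$.

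We shift the perverse $t$-structure on $\tG$ so that local systems lie in degree $0$. The words ``perverse'' and ``degree'' of a complex refer to this normalization. Put $\la1\ra=[1](1/2)$. With $\iota$ the inversion map, put
\[
X^\vee=\iota^*\mathcal Hom(X,\Ql),\qquad X\diamond Y=(Y^\vee*X^\vee)^\vee .
\]
Up to shift and twist, $\diamond$ is convolution without supports. We have $\Hom(X*Z,Y)=\Hom(X,Y\diamond Z^\vee)$, equivariantly or not \cite[App.~A]{BD}.

\subsection{Sheaf-function correspondence and Shintani descent}\label{s:fun}
For $m\ge1$, let $V_{n,m}$ be the space of $G$-invariant functions on commuting pairs $(x,y)\in GF^n\times GF^m$. Such pairs are the $\mathbb F_{q^m}$-points of the stack $GF^n/G$. In particular $V_{0,1}$ is the space of class functions on all pure inner forms of $G^F$. Convolution in $x$ makes $\bigoplus_nV_{n,m}$ an algebra. Put
\[
f^\dagger(x,y)=\overline{f(x^{-1},y)},\qquad \lambda(f)=\sum_{y\in GF^m/G}\frac{f(1,y)}{|G^y|},\qquad \la f,f'\ra=\lambda(f*f'^\dagger).
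\]

A Weil structure $\psi:F^{m*}X\to X$ lets $y$ act on the stalk $X_x$. The trace function is $T_{X,\psi}(x,y)=\tr(y^{-1},X_x)$, also written $T_X$ or $T_{X,m}$. We have $T_{X*Y}=T_X*T_Y$. If $A,A'$ are simple perverse sheaves, pure of weight $0$ and either equal or geometrically distinct, then
\begin{equation}\label{e:asym}
T_{A^\vee}=T_A^\dagger,\qquad \la T_{A,m},T_{A',m}\ra\longrightarrow\delta_{A,A'}\quad(m\to\infty).
\end{equation}
These are theorems of Gabber and Deligne; see \cite[Ch.~1]{K}. For $n\ne0$, the trace functions of the $F^m$-stable $W_{loc}\in\D_n$ form an orthonormal basis of $V_{n,m}$.

Let $\rho\in\Irr(G,F^m)$ be a representation of $G^y$, and put $d_\rho=\dim\rho/|G^y|$. Extend $\rho$, with finite image, to its stabilizer in the centralizer of $y$ in $\tG$. Let $\chi_{\rho,n}\in V_{n,m}$ be the character of this extension on $GF^n$, or zero if the stabilizer misses $GF^n$. Write $\chi_\rho=\chi_{\rho,0}$. The nonzero $\chi_{\rho,n}$ form an orthonormal basis of $V_{n,m}$, and their values are algebraic integers. For nonzero factors,
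\begin{equation}\label{e:chars}
\chi_{\rho,n}*\chi_{\rho',n'}=\delta_{\rho,\rho'}\,d_\rho^{-1}\chi_{\rho,n+n'} .
\end{equation}

The substitution $x=zy^n$ gives isometries
\begin{equation}\label{e:sh}
V_{n,1}\cong V_{0,1}
\end{equation}
which are compatible with convolution. For $n\geq1$ and $W\in\Irr(G,F^n)^F$, the \emph{Shintani descent} $\Sh_n(W)\in V_{0,1}$ is the image of $T_{W_{loc}}$ for a Weil structure of finite order (cf.\ \cite{De4}). It is defined up to a root of unity.

Let $(\Theta f)(z,y)=f(z,zy)$ be the twisting operator on $V_{0,1}$. The twist $\theta_C$ of $C\in\D_0$ is the action of $z^{-1}$ on $C_z$. For $W\in\Irr(G,F)$, the \emph{canonical} Weil structure on $W_{loc}$ is the one for which $x$ acts trivially on the stalk at $x$. With this structure, and for $C$ with scalar endomorphisms, the definitions give
\begin{equation}\label{e:theta}
\Sh_1(W)=\Theta\chi_W,\qquad \Theta T_C=\theta_CT_C,\qquad \lambda(f*\Theta f')=\lambda(\Theta f*f').
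\end{equation}

\subsection{Crossed $S$-matrices}
Let $(\bigoplus_n\M_n,\circ)$ be a semisimple braided $\Z$-crossed category, with the generator of $\Z$ acting by $F$. For $C\in\M_0$, $\psi:F^*C\cong C$ and $M\in\M_1$, let $\gamma_{C,\psi,M}$ be the inverse of
\[
C\circ M\xrightarrow{\psi^{-1}}F^*C\circ M\longrightarrow M\circ F^*C\longrightarrow C\circ M ,
\]
where the last two arrows are crossed braidings. For simple $M'$, let $\gamma^{M'}_{C,\psi,M}$ be its trace on $\Hom(M',C\circ M)$.

Suppose that $\M_0$ is modular with positive dimensions and that $\M_1$ is an invertible $\M_0$-module category. Let $(\dim M)$ be the Frobenius--Perron vector of $\M_1$, normalized by $\sum_M(\dim M)^2=\dim\M_0$. The \emph{crossed $S$-matrix} for the positive module trace \cite[Def.~2.4]{De3} has entries
\[
S_{C,\psi,M}=\sum_{M'}\dim M'\cdot\gamma^{M'}_{C,\psi,M}.
\]

\subsection{Main results}
Let $G$ be any affine algebraic group over $\mathtt k$. We will define a set $CS(G)$ of isomorphism classes in $\D_G(G)$, called \emph{character sheaves}, a partition $CS(G)=\coprod_{c\in\mathbb L(G)}CS_c(G)$ into \emph{$\mathbb L$-packets}, and integers $t_c$.

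\begin{thm}\label{t:cat}
Each packet is finite. The direct sums of objects of $CS_c(G)$ form a semisimple full subcategory $\M_c\subset\D_G(G)$ with simple objects $CS_c(G)$. Under a truncated convolution, $\M_c$ is a modular category with positive dimensions, and $\dim\M_c$ is the square of an integer. All these data are compatible with automorphisms of $G$.
\end{thm}

\begin{thm}\label{t:main}
Let $F$ be any $\mathbb F_q$-Frobenius of $G$.

(i) The functions $T_{C,\psi}$ for $C\in CS(G)^F$, scaled to have norm $1$, form an orthonormal basis of $V_{0,1}$. There is a partition $\Irr(G,F)=\coprod_{c\in\mathbb L(G)^F}\Irr_c(G,F)$ such that $\Irr_c(G,F)$ and $CS_c(G)^F$ span the same subspace.

(ii) For $c\in\mathbb L(G)^F$, the objects $M_W=W_{loc}[t_c]$ with $W\in\Irr_c(G,F)$ are the simple objects of an invertible $\M_c$-module category, whose associated autoequivalence is $F$. For all $C\in CS_c(G)^F$ and all $\psi:F^*C\cong C$,
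\begin{equation}\label{e:main}
\la T_{C,\psi},\chi_W\ra=\frac{q^{-t_c/2}}{\sqrt{\dim\M_c}}\;S_{C,\psi,M_W}.
\end{equation}
\end{thm}

\begin{thm}\label{t:sh}
There is $n_0\geq1$ such that the basis $\Sh_n(\Irr(G,F^n)^F)$ depends, up to scalars, only on $n$ modulo $n_0$. When $n_0$ divides $n$, it agrees up to scalars with the basis $\{T_C\}_{C\in CS(G)^F}$.
\end{thm}

The proof also describes the dimensions of the irreducible representations.

\begin{cor}\label{c:dim}
For $W\in\Irr_c(G,F)$ there is a Laurent polynomial $P_W(v)$ with leading term $\frac{\sqrt{\dim\M_c}}{\dim M_W}v^{t_c}$ and the following property. For some $m_0$ and all $m\equiv1\pmod{m_0}$, the numbers $d_\rho^{-1}$, $\rho\in\Irr_c(G,F^m)$, are the numbers $P_W(q^{m/2})$, with multiplicities.
\end{cor}

\begin{rk}
If $G^\circ$ is unipotent, packets correspond to minimal idempotents $e$, and no truncation occurs. In the notation of \cite{De3}, $t_c=\dim G+n_e$, and \eqref{e:main} is \cite[Thm.~2.30(ii)]{De3}. If $G^\circ$ is reductive, $CS(G)$ consists of shifts of the simple $G$-equivariant objects built from Lusztig's character sheaves. In general, character sheaves need not be shifted perverse sheaves; this already happens for solvable groups \cite{De5}.
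\end{rk}

\section{Reduction to the Heisenberg case}\label{s:red}

We construct \emph{chains} of triples $(G_i,H_i,\N_i)$, starting from $(G,1,\Ql)$. Here $H_i$ is a connected normal unipotent subgroup of $G_i$, and $\N_i$ is a $G_i$-invariant multiplicative local system on $H_i$.

Let $U_i$ be the unipotent radical of $G_i$, and let $Z_i/H_i$ be the neutral component of the center of $U_i/H_i$. Commutators and $\N_i$ define a homomorphism $\phi:U_i/H_i\to(Z_i/H_i)^*$ to the Serre dual. Let $H_{i+1}/H_i$ be the neutral component of the kernel of $\phi$ on $Z_i/H_i$. The commutator pairing is trivial on $H_{i+1}/H_i$. Hence $\N_i$ extends to $H_{i+1}$, and its extensions form a torsor $\mathcal Y$ under $(H_{i+1}/H_i)^*$ \cite[\S7, App.~A]{Bo1}. If $H_{i+1}\ne H_i$, choose $\N_{i+1}\in\mathcal Y$ and let $G_{i+1}$ be its stabilizer. Otherwise stop.

When we stop, $\phi$ is an isogeny on $Z_i/H_i$. The connected normal subgroup $(\ker\phi)^\circ$ of $U_i/H_i$ then meets the center in a finite group, so it is trivial. Thus $U_i=Z_i$. The last triple is therefore \emph{Heisenberg}: $U_i/H_i$ is commutative and $\phi$ is an isogeny.

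Let $e_i=\N_i\otimes\omega_{H_i}$, where $\omega$ is the dualizing complex. The equivariant Fourier--Deligne transform \cite[\S3]{De2} turns convolution on $e_i\D_{G_i}(H_{i+1})$ into the tensor product on $\D_{G_i}(\mathcal Y)$. It sends $\operatorname{ind}e_{i+1}$ to the constant sheaf on the orbit of $\N_{i+1}$, extended by zero. So $\operatorname{ind}e_{i+1}$ is a locally closed idempotent, and different orbits give orthogonal idempotents. Since $H_{i+1}$ is normal in $G_i$, the idempotent $e_{i+1}$ satisfies the Mackey condition. By \cite[Prop.~4.4(vii),(ix)]{De3}, induction with compact supports
\[
e_{i+1}\D_{G_{i+1}}(G_{i+1})\longrightarrow e_i\D_{G_i}(G_i)
\]
is fully faithful and respects convolution and braiding. If $F$ preserves the chain, the same holds on all cosets of $\tG$.

Let $(G',H,\N)$ be the last triple of a chain, and let $e$ be its idempotent. In \S\ref{s:heis} and \S\ref{s:trunc} we define character sheaves and packets in $e\D_{G'}(G')$. We \emph{define} those of $G$ by inducing them, for all conjugacy classes of chains, and we keep the same $t_c$ and $\M_c$. Nonconjugate chains give disjoint sets. The construction is compatible with automorphisms.

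Now take $y\in GF$ preserving the $i$-th triple. By Lang's theorem and Serre duality, the characters of $H_{i+1}^y$ extending the character defined by $\N_i$ correspond to the points of $\mathcal Y^y$. So Clifford theory applies at each step. It shows that $\Irr(G,F)$ is a disjoint union over the $F$-stable conjugacy classes of chains. For such a class we may change $F$ by an inner automorphism so that it preserves the chain. The corresponding piece is then obtained, bijectively by induction, from the elements of $\Irr(G',F)$ lying over $\N$.

Induction preserves $d_W$. It commutes with $W\mapsto W_{loc}$ and with taking trace functions \cite[Lem.~4.5, Prop.~4.7]{De3}, and hence with Shintani descent. It therefore suffices to prove our results in the Heisenberg case, for the $e$-parts of all categories and function spaces.

\section{The Heisenberg case}\label{s:heis}

From now on $(G,H,\N)$ is Heisenberg and $F$-stable. Let $U$ be the unipotent radical, $L=G^\circ/U$, and $\pi:G^\circ\to L$ the projection. Let $K$ be the finite $p$-group $\ker\phi$. The full subcategory $\E=e\D_U(\tG)$ of $\D(\tG)$ is monoidal with unit $e$.

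We use the following result \cite{De1}, \cite[Thm.~6.1]{De3}. For $\gamma\in\tG/U$ we have $e\D_U(U\gamma)=D^b(\F_\gamma)$, where $\F_\gamma$ is semisimple with finitely many simple objects, consisting of shifted perverse sheaves. The sum $\bigoplus_\gamma\F_\gamma$ is a rigid braided crossed category, and $\F_1$ is a pointed modular category with group $K$. The cited results apply because any finite subset of $(G/U)(\mathtt k)$ lies in a finite $F$-stable subgroup.

For $M\in\F_\gamma$, the functor $-*M$ is adjoint on both sides to convolution with the dual of $M$. So it agrees with $-\diamond M$ up to shift and twist. It therefore preserves purity. It is $t$-exact by Artin's theorem, applied to the affine map $\tG\times^HU\gamma\to\tG$.

\subsection{The oscillator sheaf}

\begin{prop}\label{p:osc}
There is a $G^\circ$-equivariant $\Omega\in\E$, supported on $G^\circ$, such that $j(X)=\pi^*X\otimes\Omega$ defines a monoidal functor $\D(L)\to\E$ with the following properties.

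(i) Fix $\gamma\in\tG/U$. The functors $X\mapsto j(X)*M$, for $M\in\F_\gamma$ simple, are fully faithful, preserve purity, and are $t$-exact up to a common shift. The part of $\E$ on $G^\circ\gamma$ is the direct sum of their images.

(ii) We have $M*j(X)\cong j({}^\gamma X\otimes\cL_\gamma)*M$ for a multiplicative local system $\cL_\gamma$ on $L$.

(iii) Let $\Omega_g$ be the restriction of $\Omega$ to $Ug$. For $Y\in\E$, we have ${}^gY\cong\Omega_g*Y*\Omega_{g^{-1}}$, in families over $g\in G^\circ$.

The object $\Omega$ is unique up to tensoring with a multiplicative local system on $L$.
\end{prop}

\begin{proof}
For a variety $S\to\tG/U$, a \emph{family} over $S$ is an object of the $e$-part of $\D_U(\tG\times_{\tG/U}S)$. Families can be convolved fiberwise; we write $\star$ for this.

Suppose first that $S\to\tG/U$ is constant with value $\gamma$. Then every family is $\bigoplus_MX_M\boxtimes M$ with $X_M\in\D(S)$, and the summands are orthogonal. Indeed, coevaluation for $M$ gives a natural map to such a sum. This map commutes with restriction to points of $S$, where it is an isomorphism by semisimplicity.

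\emph{An invertible family.} Choose $n$ large such that $F^n$ acts trivially on $K$. Then $\F_{F^n}\cong\F_1$ as a module category, so its simple objects are invertible and form a $K$-torsor. Let $\tau$ be one of them. It is an irreducible representation of $U^{F^n}$, of dimension a power of $p$.

For large $n$, the group $L^{F^n}$ has no nontrivial $p$-quotient, and its Schur multiplier has order prime to $p$ \cite{St}. The first fact shows that $L^{F^n}$ fixes $\tau$. The obstruction to extending $\tau$ is killed by $\dim\tau$, so the second fact shows that $\tau$ extends to $(G^\circ)^{F^n}$. We obtain a $G^\circ$-equivariant shifted local system $\Omega^{(n)}$ on $G^\circ F^n$ whose fibers are invertible.

The fiberwise convolution of $\Omega^{(n)}$ with its dual has the form $X\boxtimes e$, where $X$ has one-dimensional stalks. Since $G^\circ$ acts transitively on $LF^n$, the equivariant sheaf $X$ is lisse. So $\Omega^{(n)}$ is an invertible family. Hence $\Omega'=\Omega^{(n)}*\tau^{-1}$ is an invertible family over $L$, with fiber $e$ at $1$.

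\emph{Multiplicativity.} Let $\mu$ be the multiplication of $L$. By invertibility, $\Omega'\star\Omega'\cong X\otimes\mu^*\Omega'$ for a rank one local system $X$ on $L\times L$. It is defined over a finite field, so it has finite order \cite[1.3.4]{D}. By associativity it is a $2$-cocycle in the complex $H^1(L^\bullet,\mathbb Q/\Z)$ given by the nerve of $L$.

The prime-to-$p$ part of $X$ vanishes by the K\"unneth formula, since $X$ is trivial on $L\times1$ and $1\times L$. For the $p$-part, use the Artin--Schreier--Witt sequence of complexes
\[
0\to\Z/p^s\to W_s(\mathcal O(L^\bullet))\to W_s(\mathcal O(L^\bullet))\to H^1(L^\bullet,\Z/p^s)\to0 .
\]
The first complex is acyclic in positive degrees. So are the next two, because $H^i(L,\mathtt k)=0$ for $i>0$ \cite[II.4.13]{J}. Hence so is the last, and $X$ is a coboundary.

Twisting $\Omega'$ by a rank one local system, we get $\Omega$ with $\Omega\star\Omega\cong\mu^*\Omega$. Normalize this isomorphism at $(1,1)$. It is then associative because $L$ is connected, so $j$ is monoidal. Two such families differ by a multiplicative local system.

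Convolution with $\Omega$ identifies families with constant image $\gamma$ with families over $L\gamma$. This gives the decomposition in (i). Exactness and purity follow because $-*M$ has these properties, and $j(X)*\tau$ is $\pi^*X$ tensored with a shifted local system. Uniqueness gives ${}^\gamma\Omega\cong\Omega\otimes\pi^*\cL_\gamma$. The crossed braiding $M*Y\cong{}^\gamma Y*M$ then gives (ii), and its version in families gives (iii). Finally, (iii) applied to $Y=\Omega$ shows that $\Omega$ is $G^\circ$-equivariant.
\end{proof}

\subsection{The Hecke category}\label{s:hecke}
Let $B$ be an $F$-stable Borel subgroup of $G^\circ$. Let $\bar N$ be the unipotent radical of $\bar B=B/U$, and put $T=\bar B/\bar N$. Choose a finite $F$-stable subgroup $\Gamma\subset G/U$ that normalizes $\bar B$ and meets every component. Fix an integer $h$, prime to $p$ and divisible by the orders of the $\cL_\gamma$. We may enlarge $h$ at any time.

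For $w$ in the Weyl group and $\cL$ a multiplicative local system on $T$ of order dividing $h$, let $\IC_{w,\cL}\in\D(L)$ be the usual simple object attached to $\bar Bw\bar B$. Let $\mathcal P$ be the set of objects
\[
j(\IC_{w,\cL})*M,\qquad M\in\F_\gamma\text{ simple},\quad\gamma\in\Gamma\rtimes\Z,
\]
shifted to be perverse. They generate a triangulated subcategory $\cH\subset\E$.

Put $f=j(\omega_{\bar N})$ and $f_\cL=j(\cL_{\bar B})$. Each $P\in\mathcal P$ has a left monodromy $\cL'$ and a right monodromy $\cL$. Up to shift, $P$ is a summand of $f_{\cL'}*P$ and of $P*f_\cL$. We call $P$ \emph{balanced} if $\cL=\cL'$. By Proposition \ref{p:osc}(iii), this holds exactly when $P$ is equivariant for conjugation by $B$. Let $\cH_B\subset\D_B(\tG)$ be the preimage of $\cH$.

We need the standard theory of monodromic Hecke categories \cite[\S\S1--2]{L4}, \cite[\S\S2--4]{LY}. The stalks of $\IC_{w,\cL}$ are pure, with Frobenius eigenvalues roots of unity times powers of $q^{1/2}$. A convolution of two such objects is filtered by their proper convolution tensored with the groups $H^i_c(\bar B)[-i]$. The proper convolution is described by the canonical basis of the monodromic Hecke algebra, which has two-sided cells, an $a$-function and an asymptotic ring $J$.

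By a \emph{cell} we mean a $G$-orbit of such two-sided cells, or the corresponding subset of $\mathcal P$. Cells are ordered so that smaller cells generate smaller ideals. By Proposition \ref{p:osc}, $\cH$ is the crossed product of the Hecke category of $L$ with the categories $\F_\gamma$. For an $F$-stable cell $c$ we therefore have the following.
\begin{enumerate}
\item[(H1)] The subcategories $\cH_{<c}\subset\cH_{\le c}$ are two-sided ideals of $\cH$, stable under $\vee$.
\item[(H2)] There is an integer $b$, equal to $a(c)$ plus a constant, with the following property. For $P,P'\in c$, modulo $\cH_{<c}$ the complex $P*P'$ lies in degrees $\le b$, and $H^b(P*P')$ is pure of weight $b$. Write $P\cdot P'$ for the class of $H^b(P*P')$. This product is associative, and $\vee$ reverses it.
\item[(H3)] For all $P,P'\in c$, the object $P'$ occurs in $P_1\cdot P\cdot P_2$ for some $P_1,P_2\in c$ with $P_1$ supported on $G$.
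\end{enumerate}

We next fix Weil structures. A fusion category has finitely many monoidal autoequivalences up to isomorphism, and likewise an invertible bimodule category has finitely many bimodule autoequivalences \cite{ENO1,ENO2}. So some power of $F$ is monoidally isomorphic to the identity on $\bigoplus_{\gamma\in\Gamma\rtimes\Z}\F_\gamma$. This gives Weil structures on the objects $M$ that are compatible with convolution. Their weights are additive, so after rescaling by a character of $\Z$ they have weight $0$.

Together with the usual structures on $\IC_{w,\cL}$ and the multiplicative structure on $\Omega$, we obtain \emph{normalized} Weil structures of weight $0$ on all $P\in\mathcal P$. Call a complex \emph{Tate} if, for some power of $F$, its simple constituents are normalized objects up to twists $(i/2)$. Convolution and $\vee$ preserve Tate objects of $\cH$. The Bruhat stratification shows that the groups $\Hom^i$ between Tate objects, in $\cH$ and in $\cH_B$, are Tate.

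\subsection{Character sheaves}
Let $\Av:\D_B(\tG)\to\D$ be the right adjoint of the forgetful functor. It is the pushforward along a smooth proper map with fiber $G/B$. Put $\nu=\dim G/B$ and $\ch=\Av\la\nu\ra$.

For balanced $P$, the complex $\ch(P)$ is pure of weight $0$. It is thus a sum of shifted simple perverse sheaves, with multiplicities symmetric about degree $0$. Let $\I=\coprod_n\I_n$, with $\I_n\subset\D_n$, be the set of these simple sheaves. Each $\I_n$ is finite. Let $\C\subset e\D$ be the triangulated subcategory that they generate.

Using only those $P$ in cells $\le c$, or $<c$, we define $\C_{\le c}$ and $\C_{<c}$ in the same way. Let $\I_c$ be the set of $A\in\I$ that lie in $\C_{\le c}$ but not in $\C_{<c}$, and put $\I_{c,n}=\I_c\cap\I_n$.

\begin{prop}\label{p:cs}
(i) An object $X\in e\D$ lies in $\C$ if and only if $f*X\in\cH$. The category $\C$ is an ideal of $e\D$, stable under $\vee$. The same holds for $\C_{\le c}$ and $\C_{<c}$ when $c$ is $F$-stable. The sets $\I_{c,0}$, over all cells $c$, partition $\I_0$.

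(ii) For $n\ne0$ and $h$ sufficiently divisible, $e\D_n\subset\C$.

(iii) The objects of $\I$ have normalized Weil structures of weight $0$ such that $\ch$, $*$ and $\vee$ preserve Tate objects. For $A\in\I_0$, the stalk $A_1$ is Tate and $R\Gamma_c(\mathrm{pt}/G,A_1)$ is pure.

(iv) For $X,Z\in e\D$ and $Y\in\C$, the canonical map $X*(Y\diamond Z)\to(X*Y)\diamond Z$ is an isomorphism.
\end{prop}

\begin{proof}
(i) The complex $\ch(P)$ is the integral over $G/B$ of the conjugates of $P$. Stratify $G/B$ by $B$-orbits, with representatives $\dot w\gamma$. By Proposition \ref{p:osc}(iii), $f*\ch(P)$ is an iterated extension of shifts and twists of the objects
\[
f*\Omega_{\dot w}*{}^\gamma P*\Omega_{\dot w^{-1}}*f .
\]
So it is Tate, and it lies in $\cH_{\le c}$ if $P$ does.

Conversely, $\ch(f)$ is induced from $j$ of the Springer sheaf of $L$, up to shift. So it contains a shift of $e$ as a summand. Hence a shift of $X$ is a summand of $\ch(f)*X=\ch(f*X)$. This proves the criterion, and also its versions for cells. It shows that each $A\in\I_0$ has a smallest cell: if $f*A$ lies in both $\cH_{\le c}$ and $\cH_{\le c'}$, then $A$ comes from a cell below both.

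For $X\in e\D$ we have $X*\ch(P)=\ch(X*P)$. Since $X$ commutes with $f_\cL$, a shift of $X*P$ is a summand of $(f_\cL*X*f_\cL)*P$, where $f_\cL*X*f_\cL\in\cH$. So the ideal property follows from (H1). Finally, $\Av$ commutes with $\vee$ up to shift and twist.

(ii) For $X\in e\D_n$, write $f*X$ as a sum of objects $j(Y)*M$. Each $Y$ is $\bar N$-equivariant on both sides. On a Bruhat cell, conjugation equivariance makes $Y$ equivariant, up to the twist $\cL_\gamma$, for translation through a Lang isogeny of $T$. So its cohomology sheaves there are sums of multiplicative local systems of finite order. Thus $f*X\in\cH$ for suitable $h$.

(iii) Up to shift and twist, $\Hom^\bullet(\ch P,\ch P')=\Hom^\bullet_B(f*\ch P,P')$, which is Tate. Hence all Frobenius eigenvalues on the multiplicity spaces of a given $A$, in all the $\ch(P)$, agree up to roots of unity and powers of $q^{1/2}$. Normalize $A$ so that they are Tate. For $A,A'\in\I$, the constituents of $A*A'$ occur, up to twist, in some $\ch(P)*\ch(P')$. This is $\ch(f*\ch(P)*P')$, which is Tate.

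The stalk $\Av(P)_1$ is filtered by copies of $P_1$ tensored with the cohomology of $G/B$, so it is Tate. Moreover $R\Gamma_c(\mathrm{pt}/G,\Av(P)_1)=R\Gamma_c(\mathrm{pt}/B,P_1)$. This is pure because $P_1$ is. Both properties pass to $A$.

(iv) Write $\partial_{X,Y,Z}$ for the map. It is the mate of the associator for $*$, and it is natural in $Y$. So we may take $Y=\Av(P)$. The projection formulas for the proper map defining $\Av$ identify $\partial_{X,\Av P,Z}$ with $\Av(\partial_{X,P,Z})$. We may now forget equivariance.

Since $P$ is a summand of $P*f_\cL$ up to shift, the identity
\[
\partial_{X*P,f_\cL,Z}=\partial_{X,P*f_\cL,Z}\circ(X*\partial_{P,f_\cL,Z})
\]
reduces us to $Y=f_\cL$ and arbitrary $X,Z\in\E$. The objects $M$ are dualizable, so Proposition \ref{p:osc} reduces us further to $Y=\cL_{\bar B}$ and $X,Z\in\D(L)$.

Both sides are now pushforwards from the variety of triples $(x,\beta,z)\in L\times\bar B\times L$. The multiplication map factors as $(x,\beta,z)\mapsto(x\bar B,x\beta z)$ followed by a proper projection. Locally on $L/\bar B$, write
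\[
x=g\beta_1,\qquad \beta=\beta_1^{-1}\beta_2^{-1},\qquad z=\beta_2g' .
\]
The complex is the external product of one in $(g,\beta_1)$ and one in $(\beta_2,g')$. The two sides apply the $!$-pushforward in $\beta_1$ and the $*$-pushforward in $\beta_2$ in the two possible orders. They agree by the K\"unneth formula.
\end{proof}

The $\mathbb L$-packets are indexed by the cells $c$. The packet $CS_c(G)$ consists of the objects $A[t_c]$ with $A\in\I_{c,0}$, where $t_c$ is defined in \S\ref{s:trunc}. Borel subgroups are conjugate, and $\Omega$ is unique up to a multiplicative local system. So the packets are independent of our choices and are permuted by automorphisms of $(G,H,\N)$.

\section{Grothendieck ring of Weil sheaves}\label{s:ring}

\subsection{An integrality lemma}
We use the Hadamard quotient theorem \cite{vdP}. It states that if $a_s,b_s$ are linear recurrence sequences in characteristic $0$, with $b_s\ne0$ and all $a_s/b_s$ in a finitely generated ring, then $a_s/b_s$ is a linear recurrence sequence.

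\begin{lem}\label{l:int}
Let $A_i$ be finitely many geometrically simple, geometrically distinct perverse sheaves on a quotient stack over $\mathbb F_q$, pure of weight $0$. Let $c_i\in\Qb(v)$. Suppose that $\sum_ic_i(q^{m/2})T_{A_i,m}$ takes algebraic integer values for all large $m\equiv1\pmod{m_0}$. Then $c_i\in\Qb[v^{\pm1}]$ for all $i$.
\end{lem}

\begin{proof}
Suppose that some $c_i$ has a pole at $\zeta\ne0$. Write $c_i=Q_i/Q$ with polynomials such that $Q(\zeta)=0$ and not all $Q_i(\zeta)$ vanish. Among the $A_i$ with $Q_i(\zeta)\neq0$, choose a maximal support, and let $I$ index those having this support.

On a dense open part of this support, the $A_i$ with $i\in I$ are distinct irreducible local systems, with a common shift and weight. We may shrink it so that the other $A_i$ with $Q_i(\zeta)\ne0$ vanish there. By Deligne's orthogonality relations, for a large $d\equiv1\pmod{m_0}$ it has an $\mathbb F_{q^d}$-point $x$ with
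\[
\sum_{i\in I}Q_i(\zeta)T_{A_i,d}(x)\ne0 .
\]

Put $v_0=q^{d/2}$ and $k=1+m_0s$ for $s\geq0$. The sequences
\[
a_s=\sum_iQ_i(v_0^k)\,T_{A_i,dk}(x),\qquad b_s=Q(v_0^k)
\]
are exponential polynomials in $s$. Their quotient lies in the ring of integers of a fixed number field. So $b$ divides $a$ in the ring of exponential polynomials.

For each $z\in\mathbb C$, the rule $\sum_\mu p_\mu(s)\mu^s\mapsto\sum_\mu p_\mu(0)|\mu|^z$ is a homomorphism from this ring to $\mathbb C$. Choose $z$ with $v_0^{1+m_0z}=\zeta$. Then $b$ maps to $Q(\zeta)=0$. For $i\in I$, all Frobenius eigenvalues at $x$ have the same absolute value. So $a$ maps to a nonzero multiple of $\sum_{i\in I}Q_i(\zeta)T_{A_i,d}(x)$. This is a contradiction.
\end{proof}

\subsection{The generic algebra}
Fix $r\ge1$. Take the Grothendieck group of Tate objects of $\C\cap\D_n$ with a Weil structure for $F^r$. Extend scalars to $\Qb(v)$ by sending a Frobenius eigenvalue $\zeta q^{ri/2}$, with $\zeta$ a root of unity, to $\zeta v^i$. We obtain a vector space $\K_n$.

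Its basis consists of the $F^r$-stable $A\in\I_n$, each with a Weil structure some power of which is normalized. Unstable orbits contribute zero, as in \cite[\S7.1]{De3}. We call an element \emph{constant} if its coordinates lie in $\Qb$. The space $\K=\bigoplus_n\K_n$ has two products $*$ and $\diamond$, whose structure constants are Laurent polynomials. For both products $\K_0$ is central.

Each argument below involves finitely many $n$. Call $m$ \emph{admissible} if $m\equiv r\pmod{rm_0}$, with $m_0$ sufficiently divisible. In particular $m=r$ is admissible. For admissible $m$, the $F^m$-stable and $F^r$-stable objects of $\I_n$ coincide. The specialization $v\mapsto q^{m/2}$, $A\mapsto T_{A,m}$ then respects convolution.

The stalks $A_1$ are Tate, and the orders of the groups $G^y$ are given by polynomials in $q^m$ whose roots are $0$ and roots of unity. So $\lambda$ lifts to a linear map $\K_0\to\Qb(v)$, and the poles of each $\lambda(A)$ lie among $0$ and the roots of unity. The Gram matrix $g_{A,A'}(v)=\lambda(A*A'^\vee)$ of $\K_0$ is therefore rational in $v$, and $g(\infty)=1$ by \eqref{e:asym}. For $n\ne0$ the basis of $\K_n$ is orthonormal.

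By \eqref{e:chars}, $V_{0,m}=V_{m,m}*V_{-m,m}$. So the $e$-part of $V_{0,m}$ is spanned by traces of objects $W_{loc}*W'_{loc}\in e\D_0$. Proposition \ref{p:cs} now has two consequences.
\begin{itemize}
\item The $T_{A,m}$, for stable $A\in\I_0$, span an ideal $V'_m$ of $V_{0,m}$. Thus $V'_m$ is spanned by irreducible characters.
\item For $h$ sufficiently divisible (depending on $m$), $V'_m$ is the whole $e$-part.
\end{itemize}

For large admissible $m$ these $T_{A,m}$ are linearly independent. Hence $(\K_0,*)$ is semisimple and has a unit $u$. The stable objects of $\I_n$ span $V'_m*V_{n,m}$. One inclusion holds because $\C$ is an ideal. For the other, if $\varphi$ lies in their span and is killed by $V'_m$, then $\varphi*\varphi^\dagger\in V'_m$ vanishes, so $\varphi=0$. It follows that $u$ is a unit for all of $\K$.

\begin{prop}\label{p:orth}
We have $g=1$.
\end{prop}

\begin{proof}
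For large admissible $m$, consider $\sum_\rho\chi_\rho\boxtimes\overline{\chi_\rho}$, summed over the irreducible characters in $V'_m$. Its values are algebraic integers. Its coefficients in the basis $T_A\boxtimes\overline{T_{A'}}$ are the entries of $g(q^{m/2})^{-1}$. The functions $\overline{T_{A'}}$ are traces of Verdier duals, so Lemma \ref{l:int} applies on $G/G\times G/G$. Thus $g^{-1}$ has Laurent polynomial entries. Since $g(\infty)=1$, it remains to prove that $g(v)=g(v^{-1})$.

Replacing $r$ by a large admissible $m$ does not change $g$. So we may assume that the $T_{A,r}$ are independent. Since $V'_r$ is spanned by products from $V'_r*V_{r,r}$ and $V'_r*V_{-r,r}$, the products $W*W'$ with $W\in\I_r$ and $W'\in\I_{-r}$ span $\K_0$.

Put $\varpi=u\diamond u$. By Proposition \ref{p:cs}(iv), applied twice with $u$ in the middle, for all $x,x'\in\K$ we have
\begin{equation}\label{e:two}
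x\diamond x'=(x*u)\diamond x'=x*(u\diamond x')=x*\big((x'*u)\diamond u\big)=\varpi*x*x'.
\end{equation}

The map $\vee$ is semilinear for the automorphism $\iota$ of $\Qb(v)$ that conjugates constants and inverts $v$. So $\lambda'(x)=\iota\lambda(x^\vee)$ is a linear functional on $\K_0$. For $W,W'$ as above, orthonormality gives
\[
\lambda'(W\diamond W')=\iota\lambda(W'^\vee*W^\vee)=\lambda(W*W').
\]
By \eqref{e:two} and the spanning property, $\lambda'(\varpi*x)=\lambda(x)$ for all $x\in\K_0$. Therefore
\[
g_{A,A'}(v)=\lambda'(A\diamond A'^\vee)=\iota(g_{A',A})=g_{A,A'}(v^{-1}),
\]
where the last equality holds because $g$ is Hermitian for real $v$.
\end{proof}

\begin{prop}\label{p:const}
(i) The space $\K_0$ has a constant orthonormal basis $\{\sigma_\rho\}$ which specializes, for every admissible $m$, to the irreducible characters in $V'_m$. The function $d_\rho(v)=\lambda(\sigma_\rho)$ is positive for $v>1$, and $d_\rho^{-1}$ is a Laurent polynomial.

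(ii) The product $x\bullet_\rho x'=d_\rho^2\,\sigma_\rho*x*x'$ on $\K$ has constant structure constants, and
\begin{equation}\label{e:const}
x*x'=\sum_\rho d_\rho(v)^{-1}\,x\bullet_\rho x' .
\end{equation}
Each $\sigma_\rho*\K_n$ is zero or a line with a constant generator.
\end{prop}

\begin{proof}
We use the following observation. Take a tensor in a product of the spaces $\K_n$ and their conjugates. Suppose that, for large admissible $m$, it specializes to functions with algebraic integer values and with norm independent of $m$. Then it is constant. Indeed, its coordinates are Laurent polynomials by Lemma \ref{l:int}. By Proposition \ref{p:orth}, the sum of their squared absolute values is constant for real $v$, and this forces each of them to be constant.

(i) The tensor $\sum_\epsilon\epsilon^{\otimes4}/\lambda(\epsilon)^2$, summed over the primitive idempotents of $\K_0$ over an algebraic closure, is defined over $\Qb(v)$. It specializes to $\sum_\rho\chi_\rho^{\otimes4}$, so it is constant. A sum of fourth tensor powers of independent vectors determines these vectors up to fourth roots of unity. Hence there is a constant orthonormal basis $\{\sigma_\rho\}$ that specializes to the irreducible characters for infinitely many $m$.

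The relations $\sigma_\rho*\sigma_{\rho'}=\delta_{\rho,\rho'}\,d_\rho^{-1}\sigma_\rho$ then hold identically in $v$. So $d_\rho^{-1}$ is a real Laurent polynomial. As $d_\rho$ has no poles in $(1,\infty)$, it is positive there. For every admissible $m$, the vector $\sigma_\rho$ thus specializes to a positive multiple of a primitive idempotent, of norm $1$. This is an irreducible character.

(ii) Formula \eqref{e:const} holds because $u=\sum_\rho d_\rho\sigma_\rho$. By \eqref{e:chars}, the structure tensor of $\bullet_\rho$ on $\K_n\times\K_{n'}$ specializes to $\overline{\chi_{\rho,n}}\otimes\overline{\chi_{\rho,n'}}\otimes\chi_{\rho,n+n'}$. Its squared norm is a rational function of $v$ taking only the values $0$ and $1$, so the observation applies. Finally, $\sigma_\rho\bullet_\rho-$ is a constant projector of rank at most $1$ onto $\sigma_\rho*\K_n$.
\end{proof}

Let $c$ be an $F$-stable cell. The classes of $\C_{\le c}$ and $\C_{<c}$ span ideals of $\K$ stable under $\dagger$. By orthonormality, the span $\K_c$ of the stable objects of $\I_c$ is the orthogonal complement of the second ideal in the first. So it is an ideal. It is the sum of the spaces $\sigma_\rho*\K$ with $\sigma_\rho\in\K_c$.

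Taking $r=m=1$, we have proved Theorem \ref{t:main}(i), because an $F$-stable character sheaf lies in an $F$-stable cell.

\section{Truncated convolution}\label{s:trunc}

Fix an $F$-stable cell $c$; every cell is stable under some power of $F$. In this section we work in the Verdier quotients by $\C_{<c}$ and by the preimage of $\cH_{<c}$ in $\cH_B$. They inherit $t$-structures.

Suppose that $X$ has weights $\le0$ and lies in degrees $\le i$. Its \emph{corner} in degree $i$ is the weight $i$ quotient of $H^i(X)$. It is semisimple, and it contains all constituents of $X$ of weight $i$. Let $\Phi$ be a triangulated functor that does not raise weights and raises degrees by at most $i'$. Then the corner of $\Phi(X)$ in degree $i+i'$ is computed by applying $\Phi$ to the corner of $X$ and taking the corner again \cite[Lem.~1.12]{L3}.

When using $\K$ in this section, we take $r$ so divisible that all objects in question are stable and all roots of unity that occur are $1$. Pure complexes then have nonnegative coefficients in powers of $-v$. We write $\deg$ for the degree in $v$.

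For $A\in\I_c$, let $m_A(P)$ be the coefficient of $A$ in $[\ch P]$. Put $m_A(P)=0$ if $P$ is not balanced. Let $\alpha$ be the maximum of $\deg m_A(P)$ over $A\in\I_c$ and $P\in c$, and let $\mu_A(P)\geq0$ be the coefficient of $(-v)^\alpha$. Call $A$ \emph{active} if $\mu_A\ne0$. With $b$ as in (H2), set
\[
t=t_c=b+\alpha-\nu .
\]

\begin{lem}\label{l:corner}
Let $A\in\I_c$ and let $P\in c$ be balanced. Then $A*P$ lies in degrees $\le t$, and $P'$ has multiplicity $\mu_A(P'\cdot P^\vee)$ in its corner. If $A$ is active, every balanced $P'\in c$ occurs in this corner for some $P$.
\end{lem}

\begin{proof}
The functor $X\mapsto X*P$ is left adjoint to $Y\mapsto\Av(Y\diamond P^\vee)$. Both functors preserve the filtrations by cells, so the adjunction passes to the quotients:
\[
\Hom(A*P,P'[i])=\Hom(A,\Av(P'\diamond P^\vee)[i]).
\]
By the dual of (H2) and the symmetry of $\ch$, the complex $\Av(P'\diamond P^\vee)$ lies in degrees $\ge-t$. Its lowest cohomology is pure of weight $-t$ and contains $A$ with multiplicity $\mu_A(P'\cdot P^\vee)$. So $A*P$ lies in degrees $\le t$, and the maximal semisimple quotient of $H^t(A*P)$ is pure of weight $t$, with the stated multiplicities. This quotient is therefore the corner.

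Up to a constant, the trace function of $\ch(P)$ is the average of $T_P$ under conjugation by $G^{F^m}$. If $P$ is not balanced, this average is zero, since $B^{F^m}$ acts on $T_P$ by a nontrivial character. Hence $\mu_A(P_1\cdot x)=\mu_A(x\cdot P_1)$ whenever $P_1$ is supported on $G$. If $A$ is active, (H3) gives $P_1,P_2$ with
\[
\mu_A(P'\cdot P_2\cdot P_1)=\mu_A(P_1\cdot P'\cdot P_2)>0 .
\]
Take for $P^\vee$ a suitable constituent of $P_2\cdot P_1$. It is balanced because $P'$ is.
\end{proof}

\begin{prop}\label{p:active}
Every object of $\I_c$ is active. For $A,A'\in\I_c$, the complex $A*A'$ lies in degrees $\le t$; denote its corner by $A\circ A'$. For all $A,A''\in\I_c$, the object $A''$ occurs in some $A\circ A'$.
\end{prop}

\begin{proof}
If $A'$ is active, then $A'[-\alpha]$ is a summand of some $\ch(P)$. So $A*A'[-\alpha]$ is a summand of $\ch(A*P)$. By Lemma \ref{l:corner}, $A*A'$ lies in degrees $\le t$, and its corner is a sum of active objects. By the crossed braiding, the same holds if $A$ is active and $A'$ is arbitrary.

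Fix an active $A$. By the last assertion of Lemma \ref{l:corner}, some $A*\ch(P)=\ch(A*P)$ has a nonzero corner in degree $t+\alpha$. So $\xi=A\circ A_1\ne0$ for some $A_1\in\I_c$.

The matrix entries of $A*-$ on $\K_c$ have $\deg\le t$, and the coefficient of $(-v)^t$ is $A\circ-$. By \eqref{e:const}, the image $\mathcal J$ of $A\circ-$ is the sum of the spaces $\sigma_\rho*\K$ over those $\rho$ with $\sigma_\rho*A\ne0$ and $\deg d_\rho^{-1}=t$. In particular $\mathcal J$ is an ideal of $\K$, and it contains $\xi$.

Let $A''\in\I_c$. Choose $P'\in c$ with $m_{A''}(P')$ of maximal $\deg$, say $\alpha''$. Since $\xi$ is a sum of active objects, we can choose $P$ such that $P'$ occurs in the corner of $\xi*P$. The coefficient of $A''$ in $\xi*[\ch P]\in\mathcal J$ is $m_{A''}(\xi*P)$. Its term in $(-v)^{t+\alpha''}$ is a nonempty sum of positive numbers. So $A''$ occurs in an element of $\mathcal J$, and hence in some $A\circ A'$. Thus $A''$ is active, and all the assertions follow.
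\end{proof}

Since all objects of $\I_{c,0}$ are active, $t$ does not depend on the choice of $F$.

Let $\M_n$ be the category of direct sums of objects $A[t]$ with $A\in\I_{c,n}$. Put $A[t]\circ A'[t]=(A\circ A')[t]$. In the quotient category there are natural maps $X*Y\to X\circ Y$. They identify every bracketing of an iterated $\circ$-product with the corner of the iterated convolution. So $\M=\bigoplus_n\M_n$ inherits an associator, an action of $F$, a crossed braiding and twists from $\D$, together with their compatibilities. On classes, $\circ$ is the coefficient of $v^t$ in $*$.

\begin{prop}\label{p:fusion}
The category $\M$ has a simple unit $E$. The category $\M_c:=\M_0$ is a braided fusion category whose Frobenius--Perron dimension is the square of an integer. Each $\M_n$ is an indecomposable $\M_0$-module category.
\end{prop}

\begin{proof}
By \eqref{e:const} and Proposition \ref{p:active}, $\deg d_\rho^{-1}\le t$ for all $\sigma_\rho\in\K_c$.

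Fix $A\in\I_{c,0}$. The element $\xi_0=\sum_{A'\in\I_{c,0}}A\circ A'$ has a positive coefficient on every object of $\I_{c,0}$. It is a constant combination of those $\sigma_\rho$ with $\deg d_\rho=-t$, so $\deg\lambda(\xi_0)\le-t$. By the purity in Proposition \ref{p:cs}(iii), each $\lambda(A')$ is a Laurent series in $(-v)^{-1}$ with coefficients in $\Z_{\ge0}$. No cancellation is possible, so $\deg\lambda(A')\le-t$ for all $A'\in\I_{c,0}$. Since $d_\rho=\lambda(\sigma_\rho)$, we conclude that $\deg d_\rho=-t$ for all $\sigma_\rho\in\K_c$.

The unit of $(\K_c,*)$ is
\[
\sum_{\sigma_\rho\in\K_c}d_\rho\sigma_\rho=\sum_{A'\in\I_{c,0}}\lambda(A'^\vee)A'.
\]
Its coefficient of $v^{-t}$ is a unit for $\circ$, and by positivity it is the class of an object $E\in\M_0$. Thus $E\circ X\cong X\cong X\circ E$ for all simple $X$. So $E\circ-$ and $-\circ E$ are equivalences and $E\circ E\cong E$, which makes $E$ a unit object.

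Let $E'$ be a simple summand of $E$. By Proposition \ref{p:active}, every simple $X$ occurs in some $E'\circ X'$, which is a summand of $X'$. So $E'\circ X\cong X$ for all $X$, and $E=E'$. The same proposition shows that $\M_n$ is indecomposable.

The unit of $\K_c$ is fixed by $\dagger$. Taking leading terms in $\lambda(A*A'^\vee)=\delta_{A,A'}$ therefore shows that $E$ occurs in $A[t]\circ A'^\vee[t]$ with multiplicity $\delta_{A,A'}$. So $\M_0$ is a finite semisimple braided category that is weakly rigid. Such a category is rigid, by a theorem of Etingof and Penneys \cite[Cor.~1.3]{EP}.

Put $\kappa_\rho=\lim_{v\to\infty}v^td_\rho(v)>0$. The eigenvalues of $\sum_XX\circ X^*$, summed over the simple objects of $\M_0$, are the numbers $\kappa_\rho^{-2}$. One of them is the Frobenius--Perron dimension of $\M_0$. For even $r$, the Laurent polynomial $d_\rho^{-1}$ takes integer values at infinitely many integers, so $\kappa_\rho\in\mathbb Q$. The dimension is an algebraic integer, so it is the square of an integer.
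\end{proof}

We give $\M_0$ its unique spherical structure with positive dimensions. It exists because the Frobenius--Perron dimension is an integer \cite[Props.~8.23, 8.24]{ENO1}.

\section{Proofs of the main results}\label{s:proof}

Let $c$ be $F$-stable and take $r=m=1$. Let $V_c\subset V_{0,1}$ be the span of $\Irr_c(G,F)$. By \eqref{e:sh}, each graded piece of $\K_c$ specializes onto $V_c$.

The leading coefficient of $*$ is a unital product. So \eqref{e:const} again gives $\deg d_\rho=-t$, and we define $\kappa_\rho>0$ as before. Define a product on $V_c$ by
\[
\chi_\rho\circ\chi_{\rho'}=\delta_{\rho,\rho'}\,\kappa_\rho^{-1}\chi_\rho .
\]
The products $\bullet_\rho$ are constant, so they can be computed at $v=q^{1/2}$. Hence, for all $X,Y\in\M$ with Weil structures, we have the \emph{exact} identity
\begin{equation}\label{e:exact}
T_X\circ T_Y=q^{-t/2}\,T_{X\circ Y}.
\end{equation}
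Scale the Weil structure of $E$ so that $T_E$ is the unit for $\circ$. It has norm $1$, so
\begin{equation}\label{e:unit}
T_E=\sum_\rho\kappa_\rho\chi_\rho,\qquad\sum_\rho\kappa_\rho^2=1,\qquad\la\varphi\circ\varphi',T_E\ra=\lambda(\varphi*\varphi')\quad(\varphi,\varphi'\in V_c).
\end{equation}

By \eqref{e:theta}, $\Theta$ preserves $V_c$, and the simple objects of $\M_1$ are exactly the $M_W$ with $W\in\Irr_c(G,F)$.

Give $M_W$ its canonical Weil structure. On the multiplicity spaces of $C*M_W$, the Frobenius is the action of $x^{-1}$ on the stalk at $x=x_1x_2$. On $C_{x_1}$, we have $x^{-1}=x_2^{-1}x_1^{-1}$, and $x_1^{-1}$ acts by $\theta_C$. On the stalk of $M_W$ at $x_2$, the element $x^{-1}$ acts as $x_2^{-1}x_1^{-1}x_2$ does. So the Frobenius is $\theta_C\gamma_{C,\psi,M_W}$; compare \cite[\S3]{De3}. Now \eqref{e:exact} gives
\begin{equation}\label{e:gamma}
T_{C,\psi}\circ\Theta\chi_W=q^{-t/2}\,\theta_C\sum_{W'}\gamma^{M_{W'}}_{C,\psi,M_W}\;\Theta\chi_{W'} .
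\end{equation}

\subsection{Proof of Theorem \ref{t:cat}}
It remains to show that the braiding of $\M_0$ is nondegenerate. Let $X$ be a simple object whose double braiding with every object is trivial. Replacing $F$ by a power, we may assume that $X$ has a Weil structure $\psi$.

Every constituent of $X\circ C$ has twist $\theta_X\theta_C$. So $\Theta(T_X\circ\varphi)=\theta_X\,T_X\circ\Theta\varphi$ for $\varphi\in V_c$. Each $\chi_W$ is an eigenvector of $T_X\circ-$, and therefore so is each $\Theta\chi_W$. By \eqref{e:gamma}, the matrix $R=(\gamma^{M'}_{X,\psi,M})_{M,M'}$ is diagonal.

For $C\in\M_0$, the hexagon axioms and the triviality of the double braiding identify $\gamma_{X,\psi,C\circ M}$ with $\mathrm{id}_C\circ\gamma_{X,\psi,M}$. Hence $R$ commutes with the fusion matrix $N_C$ of $C$ on $\M_1$. The matrix $\sum_CN_C$ has positive entries, because $\M_1$ is indecomposable. So $R$ is scalar. By \eqref{e:gamma}, $T_X\circ-$ is scalar, so $T_X$ is proportional to $T_E$. Orthogonality gives $X\cong E$. \qed

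It follows that each $\M_n$ is invertible. Indeed, the center of $\M_0$ is $\M_0\boxtimes\M_0^{\mathrm{rev}}$, and it maps dominantly to the category of module endofunctors of $\M_n$. The crossed braiding identifies the functor from the second factor with the functor from the first, up to $F^n$. So the first functor is dominant. It is an equivalence, since the two categories have the same Frobenius--Perron dimension \cite[\S6.3, \S7.16]{EGNO}. By \cite[Thm.~1.1]{ENO2}, $\M_n$ is the invertible module category attached to $F^n$.

\subsection{Proof of Theorem \ref{t:sh}}
Each $F$-stable packet contains an $F$-stable unit, so by Theorem \ref{t:main}(i) there are finitely many such packets. An $F$-stable element of $\Irr(G,F^n)$ lies in one of them. So we may treat one cell at a time.

Choose $n\geq1$ such that $F^n$ is isomorphic to the identity on $\M_0$. Then $\M_n\cong\M_0$ as a module category. So there is a simple $Y\in\M_n$ such that $C\mapsto C\circ Y$ is a bijection on simple objects. Let $Y'\in\M_{-n}$ be the simple object corresponding to $Y$ under $\vee$. By orthonormality, the multiplicity of $C$ in $Y\circ Y'$ equals that of $Y$ in $C\circ Y$. Hence $Y\circ Y'\cong E$, and $Y$ is invertible.

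The object $F(Y)$ differs from $Y$ by an invertible object of $\M_0$, which has finite order and commutes with $Y$. Replacing $Y$ by a power, we may assume that $Y$ is $F$-stable.

Let $\varphi\in V_c$ be its trace function, scaled to have norm $1$. Then $\varphi\circ\varphi^\dagger=T_E$, so $\varphi=\sum_\rho\eta_\rho\kappa_\rho\chi_\rho$ with $|\eta_\rho|=1$. By \eqref{e:exact}, the function
\[
\varphi^{\circ k}=\sum_\rho\eta_\rho^k\kappa_\rho\chi_\rho
\]
is, up to a scalar of absolute value $1$, the Shintani descent of the representation given by $Y^{\circ k}$. A Shintani descent takes values in cyclotomic integers. So the numbers $(\eta_\rho/\eta_{\rho'})^k\kappa_\rho\kappa_{\rho'}$ are cyclotomic, with denominators bounded independently of $k$. Thus $\eta_\rho/\eta_{\rho'}$ is a cyclotomic integer of absolute value $1$, hence a root of unity.

Replacing $Y$ by a further power, we obtain $n_0\geq1$ and an $F$-stable invertible $Y\in\M_{n_0}$ whose trace function is proportional to $T_E$. For every $n\ge0$, the functor $-\circ Y$ is a bijection from the $F$-stable simple objects of $\M_n$ to those of $\M_{n+n_0}$. By \eqref{e:exact} it preserves trace functions up to scalars. This proves the theorem. \qed

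\subsection{Proof of Theorem \ref{t:main}(ii) and Corollary \ref{c:dim}}
We first show that
\begin{equation}\label{e:pf}
\dim M_W=\kappa_W\sqrt{\dim\M_0}.
\end{equation}

Let $m$ be a sufficiently divisible multiple of $n_0$. By the previous subsection, there is $\rho\in\Irr(G,F^m)^F$ such that $\Sh_m(\rho)$ is proportional to $T_E=\sum_W\kappa_W\chi_W$. Let $x\in GF^m$ and $y\in GF$ commute, and put $z=xy^{-m}$. For the canonical Weil structure on $W_{loc}$, and up to a constant in the first equality, the definitions give
\[
\chi_{\rho,1}(y,x)=\overline{\Sh_m(\rho)(z,y)},\qquad T_{W_{loc},m}(y,x)=\overline{\chi_W(z,y)} .
\]
So $\chi_{\rho,1}\in V_{1,m}$ is proportional to $\sum_W\kappa_WT_{W_{loc},m}$. By \eqref{e:chars}, it is an eigenvector for convolution with $V_{0,m}$.

Now apply \eqref{e:const} with $r=m$. For $m$ sufficiently divisible, the leading coefficients of the convolution operators are the fusion matrices $N_C$, in the basis given by the normalized Weil structures. The canonical Weil structure on $W_{loc}$ differs from the normalized one by $\eta_W^m$, for a fixed scalar $\eta_W$. Thus $(\kappa_W\eta_W^m)_W$ is a joint eigenvector of the $N_C$.

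There are only finitely many joint eigenlines, by Proposition \ref{p:const}(ii). Two values of $m$ therefore give the same line. Taking their difference, we can make $\eta_W^m$ independent of $W$. Then $(\kappa_W)_W$ is a positive joint eigenvector, so it is the Frobenius--Perron vector. The normalization in \eqref{e:unit} gives \eqref{e:pf}.

Finally, pair \eqref{e:gamma} with $T_E=\Theta T_E=\sum_{W'}\kappa_{W'}\Theta\chi_{W'}$. By \eqref{e:unit} and \eqref{e:theta}, the left side becomes
\[
\lambda(T_{C,\psi}*\Theta\chi_W)=\theta_C\,\lambda(T_{C,\psi}*\chi_W)=\theta_C\la T_{C,\psi},\chi_W\ra .
\]
By \eqref{e:pf}, the right side becomes
\[
q^{-t/2}\,\theta_C\sum_{W'}\kappa_{W'}\,\gamma^{M_{W'}}_{C,\psi,M_W}=\theta_C\,\frac{q^{-t/2}}{\sqrt{\dim\M_c}}\;S_{C,\psi,M_W}.
\]
This proves \eqref{e:main}. Corollary \ref{c:dim} follows from Proposition \ref{p:const}(i) and \eqref{e:pf}, with $P_W=d_W(v)^{-1}$. \qed

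\end{document}
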